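\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\setlist{topsep=3pt,itemsep=2pt,parsep=0pt}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{procedure}[1]{%
  \par\medskip\hrule\vskip 3pt\noindent\textbf{#1}\par\nobreak\vskip 2pt
}{\par\vskip 3pt\hrule\medskip}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\PZK}{\mathsf{PZK}}
\newcommand{\HVPZK}{\mathsf{HVPZK}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\PP}{\mathsf{PP}}
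\newcommand{\Commit}{\textnormal{\scshape Commit}}
\newcommand{\Explain}{\textnormal{\scshape Explain}}
\newcommand{\Exch}{\textnormal{\scshape Exchange}}
\newcommand{\Public}{\textnormal{\scshape Public}}
\newcommand{\Short}{\textnormal{\scshape Short}}
\newcommand{\Fake}{\textnormal{\scshape Fake}}
\newcommand{\Finish}{\textnormal{\scshape Finish}}

\title{\bf Statistical Zero Knowledge Is Perfect\\in Expected Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\SZK=\PZK$ under the original definition of Goldwasser, Micali, and Rackoff, in
which the simulator runs in expected polynomial time. Every problem with a statistical
zero-knowledge proof has a proof in which the view of every verifier can be simulated
\emph{exactly}, with constantly many rounds, perfect completeness, and negligible soundness error.
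The main step makes any statistically hiding commitment perfectly hiding, by adapting the reserve
and correction that Paes Leme and Niazadeh designed for Bernoulli factories. It also gives perfect
zero-knowledge arguments for $\NP$ from any one-way function, with a prover that runs in expected
polynomial time. Our algorithms take exponential time with exponentially small probability. We do
not settle the variant with strict polynomial-time simulators, where equality would imply
$\SZK\subseteq\PP$.
\end{abstract}

\section{Introduction}\label{sec:intro}

An interactive proof is \emph{zero knowledge} if a simulator, without help from the prover, can
reproduce what the verifier sees. Goldwasser, Micali, and Rackoff \cite{GMR} gave the simulator
expected polynomial time. They called the proof \emph{perfect} zero knowledge if the real and
simulated views have the same distribution, and \emph{statistical} zero knowledge if the two are
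at negligible statistical distance. The corresponding classes are $\PZK\subseteq\SZK$. Quadratic
residuosity and graph isomorphism lie in $\PZK$ \cite{GMR,GMW}, and whether all of $\SZK$ does is
one of the oldest questions about these classes; see \cite{AHrel,SV,BCHTV}.

The statistical class is well understood. It is closed under complement \cite{Okamoto}, it has
complete problems \cite{SV}, and its proofs can be made public-coin and secure against dishonest
verifiers \cite{Okamoto,GSV}. The transformations behind these theorems leave a small simulation
error, which repetition shrinks but does not remove, so they do not apply to $\PZK$ \cite{Malka}.
The same gap appears for arguments, which need only be sound against efficient provers. Every
one-way function gives statistical zero-knowledge arguments for $\NP$ \cite{HNORV}, whereas the
known perfect ones use structured assumptions such as one-way permutations \cite{BCC,NOVY,DLMST}.

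\medskip
Bouland, Chen, Holden, Thaler, and Vasudevan \cite{BCHTV} gave evidence that exact simulation is
a real restriction. For simulators with a worst-case polynomial time bound, a convention common in
the later literature, they showed that perfect zero knowledge is contained in $\PP$ relative to
every oracle. They also found an oracle relative to which $\SZK\not\subseteq\PP$. (Goldreich
\cite[\S4.3.1]{Goldreich} compares the strict and the expected-time definitions.)

In this paper, we show that under the original definition exact simulation is no restriction at
all. We use the idea by which Paes Leme and Niazadeh \cite{PN} obtain efficient combinatorial
Bernoulli factories. Their algorithm has a cheap main branch that is wrong by a tiny signed
residual. With a small probability $\alpha$, the \emph{reserve}, it instead runs an expensive
\emph{correction}, a lottery over feasible \emph{anchors} that carries the residual amplified by
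$1/\alpha$. The errors cancel, and the cost of the correction is multiplied by $\alpha$. We carry
this out in the polytope of strategies of a party in an interactive protocol.

\subsection{Our results}

\paragraph{Exact hiding.} Our first result is a compiler for bit commitments. Take a scheme of
size $m$ in which no receiver distinguishes the two bits with advantage above $\frac12$. We build
a scheme with the same number of rounds that is \emph{perfectly} hiding against every receiver
and inherits the binding property of the original. Its sender runs in expected time polynomial in
$m$, and is unable to open with probability less than $2^{-m^2}$ (Theorem~\ref{thm:hiding}).

The sender splits its bit into $N$ shares and commits to each, which leaves a residual of size at
most $2^{-N}$. This alone does not pay for a correction by exhaustive search, since there can be
$2^{mN}$ transcripts. But the residual is the $N$-th tensor power of the residual of one copy. We
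can therefore amplify it by $2^N$ by doubling it in each copy, and this takes time $2^{O(m)}$ per
copy however large $N$ is.

\paragraph{Perfect zero knowledge.} Applied to the instance-dependent commitments of Ong and
Vadhan \cite{OV}, the compiler gives
\[
   \SZK=\PZK
\]
with no assumptions. Every problem in $\SZK$ has a constant-round perfect zero-knowledge proof
with perfect completeness and negligible soundness error. It also has a public-coin one whose
simulator has a running time with all fixed moments polynomial. For problems in $\SZK\cap\NP$,
both provers run in expected polynomial time given a witness (Theorem~\ref{thm:main}). It follows
that $\PZK$ is closed under complement, has a complete problem, and equals its honest-verifier
version (Corollary~\ref{cor:class}). Applied to the commitments of Haitner et al.\ \cite{HNORV},
the compiler gives perfectly hiding commitments and perfect zero-knowledge arguments for $\NP$
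from any one-way function (Theorem~\ref{thm:arg}). Here the honest sender and prover are efficient
in expectation, which is weaker than the worst-case efficiency of \cite{NOVY}.

All of these algorithms have a rare branch that takes exponential time, so there is no conflict
with \cite{BCHTV}. Some heavy tail is needed: simulators with stretched-exponential tails for all
of $\SZK$ would already imply $\SZK\subseteq\PP$ (Remark~\ref{rem:tails}).

\subsection{Related work}

\paragraph{Perfect zero knowledge.} The closest work is Malka's. His error shifting technique
\cite{Malka} moves errors out of the simulation and into completeness and soundness; it yields a
complete problem for non-interactive perfect zero knowledge and a hard problem for the public-coin
class. Our sender's rare failure to open is in the same spirit. In \cite{MalkaRounds} he
constructs perfectly hiding instance-dependent commitments for problems that already have perfect
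zero-knowledge proofs, and asks whether public-coin proofs of this kind can be collapsed to
constantly many rounds. Theorem~\ref{thm:main} shows that they can when simulators run in expected
polynomial time.

\paragraph{Protocols from commitments.} Instance-dependent commitments originate in
\cite{BMO,IOS}, and Ong and Vadhan \cite{OV} construct statistically hiding ones for all of
$\SZK$. The outer layers of our protocols are classical. We use Blum's Hamiltonicity protocol
\cite{Blum}, the guessing simulator of \cite{GMW}, and the committed challenge of Bellare, Micali,
and Ostrovsky \cite{BMO} and Goldreich and Kahan \cite{GK}. What we add to these layers is an
exact treatment of the rare events on which a commitment cannot be opened or is not binding.

\paragraph{Amplifying hiding.} It is well known that sharing a bit by exclusive-or makes the
hiding error decay exponentially \cite{DKS,SV}. The existence of our anchors is also a known kind
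of statement: it is a classical case of Gutoski's duality for strategy norms \cite{Gutoski}, and
is closely related to the coupling theorem of Lanzenberger and Maurer \cite{LM}. Our contribution
is to have the sender \emph{run} these strategies, so that the remaining error cancels at
polynomial expected cost.

\paragraph{Exact sampling.} The reserve, the amplified residual, and the anchors are taken from
\cite{PN}. There the residual is an unknown expectation and a linear Bernoulli factory amplifies
it. Here the residual of one copy can be tabulated, so no factory is needed. The broader idea of
repairing an accurate sampler by a rarely executed exhaustive computation is older; for example,
G\"obel, Liu, Manurangsi, and Pappik \cite{GLMP} use it for rapidly mixing Markov chains.

\subsection{Organization}

Section~\ref{sec:prelim} gives definitions and the published results that we use.
Section~\ref{sec:hiding} develops the compiler and proves Theorem~\ref{thm:hiding}.
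Section~\ref{sec:zk} builds the protocols and proves Theorems~\ref{thm:main} and~\ref{thm:arg}.
Appendix~\ref{app:pp} proves the containment in $\PP$ behind Remark~\ref{rem:tails}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Strategies and plans.} Consider a protocol with $t$ rounds. In round $i$ one party
sends $\rho_i$ and the other answers $a_i$. Messages are nonempty strings of prescribed lengths,
and a missing or malformed message is read as the zero string. A \emph{history} is a sequence
$h=\rho_1a_1\cdots\rho_ja_j$ with $0\le j\le t$, and a \emph{transcript} is a history with $j=t$.
The \emph{plan} $\sigma$ of an answering strategy assigns to $h$ the probability that the strategy
answers $a_1,\dots,a_j$ when it is fed $\rho_1,\dots,\rho_j$. It satisfies
\begin{equation}\label{eq:plan}
   \sigma\ge0,\qquad \sigma(\varnothing)=1,\qquad
   \sum_a\sigma(h\rho a)=\sigma(h)\quad\text{for all }h,\rho .
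\end{equation}
Conversely, every solution of \eqref{eq:plan} is the plan of the strategy that answers $a$ with
probability $\sigma(h\rho a)/\sigma(h)$. This is the sequence form of \cite{KMS}.

For a deterministic opponent $R$, write $\tau\sim R$ if the messages $\rho_i$ in $\tau$ are the
ones $R$ would send. The transcript $\tau$ then occurs with probability
$\sigma(\tau)\one\{\tau\sim R\}$. A random choice among strategies averages their plans.
Independent strategies run in parallel have the tensor product
$(\tau_1,\dots,\tau_N)\mapsto\prod_i\sigma_i(\tau_i)$ as their plan.

\begin{lemma}[Completion]\label{lem:complete}
Let $v$ be a nonnegative function on histories with $v(\varnothing)\le1$ and
$\sum_av(h\rho a)\le v(h)$ for all $h,\rho$. Define $\nu(\varnothing)=1$ and
\[
   \nu(h\rho a)=v(h\rho a)+\one\{a=0\cdots0\}\Bigl(\nu(h)-\sum_{a'}v(h\rho a')\Bigr).
\]
Then $\nu$ is a plan and $\nu\ge v$.
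\end{lemma}

\begin{proof}
Summing over $a$ gives $\nu(h)$. If $\nu(h)\ge v(h)$, then the term in parentheses is nonnegative,
so $\nu\ge v\ge0$ by induction.
\end{proof}

\paragraph{Commitments.} A \emph{base scheme} has a sender $S(b;\omega)$, with a bit $b$ and coins
$\omega\in\{0,1\}^m$, and an honest receiver whose messages are independent uniform strings. It
has \emph{size} $m$ if $m$ also bounds the sender's running time and the length of a transcript.
Let $s_b$ be the plan of $S(b;\cdot)$. The \emph{hiding error} is
\[
   \max_R\ \frac12\sum_{\tau\sim R}|s_0(\tau)-s_1(\tau)| .
\]
A pair $(b,\omega)$ \emph{opens} $\tau$ to $b$ if $S(b;\omega)$, fed the receiver's messages in
$\tau$, gives the answers in $\tau$. A scheme with another format for openings remains binding in
this one, because an honest opening can be computed from $(b,\omega,\tau)$. A transcript is
\emph{ambiguous} if it has openings to both bits. The \emph{binding error} is the largest
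probability with which a cheating sender and the honest receiver produce an ambiguous transcript.
A family of schemes is \emph{computationally binding} if every polynomial-size sender finds
openings to both bits with only negligible probability.

\paragraph{Zero knowledge.} Let $\Pi$ be a promise problem and $x$ an instance of length $n$. In
an interactive proof the verifier runs in strict polynomial time. It accepts YES instances with
probability at least $\frac23$, and NO instances with probability at most $\frac13$ whatever the
prover does. In an \emph{argument} the latter is required only for polynomial-size provers.

As in \cite{GMR,GMW}, a protocol is \emph{perfect zero knowledge} if for every polynomial-time
verifier $V^*$ there is a simulator that, on every YES instance, runs in expected polynomial time
and outputs exactly the distribution of the view of $V^*$. The simulator is not allowed to fail.
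The problems with such a proof form $\PZK$, and $\HVPZK$ asks only that the honest verifier be
simulated. The class $\SZK$ allows a negligible statistical error. It does not change if only the
honest verifier is simulated, or if simulators run in strict rather than expected polynomial time
\cite{GSV,SV}.

Our simulators are \emph{black-box}: a single algorithm, given oracle access to an arbitrary
deterministic $V^*$, samples the transcript exactly. Randomized verifiers and auxiliary inputs are
covered by fixing the coins and the auxiliary input first.

\paragraph{Running times.} Algorithms use fair bits. Rational probabilities are realized exactly
by rejection sampling, which takes a geometric number of attempts. We say that a running time $T$
has \emph{polynomial moments} if $\E T^d$ is polynomially bounded for every fixed $d$. Likewise,
``time $2^{O(m)}$'' means that $\E T^d=2^{O(m)}$ for every fixed $d$, uniformly over inputs and
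incoming messages.

\paragraph{Known results.} We use four published results.
\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item\label{f:ov} \cite{OV} For every $\Pi\in\SZK$ there is a constant-round base scheme $S_x$,
  running in polynomial time given $x$, whose hiding error is negligible on YES instances and
  whose binding error is negligible on NO instances.
\item\label{f:co} \cite{Okamoto,SV} $\SZK$ is closed under complement.
\item\label{f:am} Every $\Pi\in\SZK$ lies in $\AM$ \cite{AH}, and $\AM$ has perfect completeness
  \cite{FGMSZ}. By repetition and $\NP$-completeness, there is therefore a polynomial-time map from
  $x$ and a string $r$ of polynomial length to a directed graph $G_{x,r}$ with the following
  properties. On YES instances $G_{x,r}$ is Hamiltonian for \emph{every} $r$. On NO instances it is
  Hamiltonian for at most a $2^{-n}$ fraction of the strings $r$. For any $\Pi\in\NP$ the same holds
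  with $r$ empty, and a witness for $x$ gives a Hamiltonian cycle in polynomial time.
\item\label{f:owf} \cite{HNORV} If one-way functions exist, then there is a polynomial-time base
  scheme that has negligible hiding error and is computationally binding. We take one-way functions
  to be secure against polynomial-size circuits.
\end{enumerate}

\section{Exact hiding}\label{sec:hiding}

In this section $S$ is a base scheme of size $m$ with hiding error at most $\frac12$. We write
\[
   \mu=\frac{s_0+s_1}2,\qquad \Delta=\frac{s_0-s_1}2,\qquad\text{so that}\qquad
   s_b=\mu+(-1)^b\Delta .
\]
The signed function $\Delta$ is the \emph{residual}. The scheme is perfectly hiding when
$\Delta=0$.

\subsection{Share and repeat}\label{sec:share}

To \emph{share} a bit $b$ is to draw $(b_1,\dots,b_N)$ uniformly subject to
$b_1\oplus\dots\oplus b_N=b$. The standard way to improve hiding is to share $b$ and commit to the
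shares in parallel. As Lemma~\ref{lem:share} shows, the resulting plan is
\begin{equation}\label{eq:main}
   F_b=\mu^{\otimes N}+(-1)^b\Delta^{\otimes N}.
\end{equation}
The new residual is exponentially small in $N$, but it is nonzero whenever $\Delta$ is.

\subsection{A reserve}

Let the sender follow $F_b$ with probability $1-\alpha$ and another plan $C_b$ with probability
$\alpha$. The mixture is independent of $b$ exactly when
\begin{equation}\label{eq:target}
   \frac{C_0-C_1}{2}=-\frac{1-\alpha}{\alpha}\,\Delta^{\otimes N}.
\end{equation}
So the correction must leak the \emph{wrong} bit, and must do so $(1-\alpha)/\alpha$ times as
strongly as the main branch leaks the right one. We choose $(1-\alpha)/\alpha=2^N$. The correction
need not be able to open its commitment, and it can afford about $2^N$ steps. That is still far
too few to list the transcripts of $N$ copies.

\subsection{The correction: sharing over anchors}

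With this choice of $\alpha$, the right side of \eqref{eq:target} is $-(2\Delta)^{\otimes N}$.
Suppose that we have two plans for a \emph{single} copy whose residual is $2\Delta$, say
\begin{equation}\label{eq:anchors}
   \nu_0=\nu+2\Delta,\qquad \nu_1=\nu-2\Delta .
\end{equation}
We call them the \emph{anchors}. Sharing the bit $1-b$ and playing $\nu_{b_i}$ in copy $i$ gives,
by the same computation as in \eqref{eq:main},
\begin{equation}\label{eq:corr}
   C_b=\nu^{\otimes N}-(-1)^b\,2^N\Delta^{\otimes N},
\end{equation}
which satisfies \eqref{eq:target}. The midpoint $\nu$ cannot in general be $\mu$, since
$\mu\pm2\Delta$ may be negative. We need a plan that dominates $2|\Delta|$ on transcripts.
Lemma~\ref{lem:anchors} finds one by backward induction, in time $2^{O(m)}$. Since this time does
not depend on $N$, we can choose $N$ large enough for the reserve to pay for it.

\subsection{The scheme}

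The parameters are
\[
   N=m^2,\qquad \alpha=\frac1{2^N+1}.
\]
The receiver runs $N$ independent copies of the base receiver in parallel. A \emph{valid opening}
of $\tau=(\tau_1,\dots,\tau_N)$ to $b$ is a list $o=(b_i,\omega_i)_{i\le N}$ such that
$(b_i,\omega_i)$ opens $\tau_i$ for each $i$ and $\bigoplus_ib_i=b$.

\begin{procedure}{$\Commit(b)$}
\begin{enumerate}[leftmargin=2em]
\item Go to step 2 with probability $1-\alpha$, and to step 3 otherwise.
\item \emph{(Main branch.)} Share $b$ as $(b_1,\dots,b_N)$. Run $S(b_i;\omega_i)$ in copy $i$,
  with independent uniform $\omega_i$. Keep $o=(b_i,\omega_i)_{i\le N}$ and stop.
\item \emph{(Correction.)} Tabulate the anchors $\nu_0,\nu_1$. Share $1-b$ as $(b_1,\dots,b_N)$.
  Play $\nu_{b_i}$ in copy $i$, independently across copies. Keep $o=\bot$ and stop.
\end{enumerate}
\end{procedure}

Let $w_b(\tau,o)$ be the probability that $\Commit(b)$, fed the receiver's messages in $\tau$,
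gives the answers in $\tau$ and keeps $o$.

\begin{theorem}[Exact hiding]\label{thm:hiding}
Let $S$ be a base scheme of size $m$ with hiding error at most $\frac12$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item $\Commit(0)$ and $\Commit(1)$ have the same plan $M$. That is, $\sum_ow_b(\tau,o)=M(\tau)$
  for both $b$.
\item The running time of $\Commit(b)$ has polynomial moments. It keeps a valid opening to $b$
  unless it enters the correction, which happens with probability $\alpha<2^{-m^2}$.
\item There is a procedure $\Explain(\tau,b)$ that, whenever $M(\tau)>0$, outputs $o$ with
  probability exactly $w_b(\tau,o)/M(\tau)$, in time $2^{O(m)}$.
\end{enumerate}
Moreover, whatever the hiding error, valid openings of $\tau$ to both bits contain openings of
some $\tau_i$ to both bits.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:hiding}}

We first construct the anchors, and then verify the formula for sharing.

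\begin{lemma}[The anchors]\label{lem:anchors}
There is a plan $\nu$ for which $\nu_0$ and $\nu_1$ in \eqref{eq:anchors} are plans. The values of
$s_0,s_1,\nu,\nu_0,\nu_1$ are multiples of $2^{-m}$, and they can all be tabulated in time
$2^{O(m)}$.
\end{lemma}

\begin{proof}
Put $v(\tau)=2|\Delta(\tau)|=|s_0(\tau)-s_1(\tau)|$ on transcripts, and
$v(h)=\max_\rho\sum_av(h\rho a)$ on shorter histories. A deterministic receiver chooses its message
separately after each history, so backward induction gives
\[
   v(\varnothing)=\max_R\sum_{\tau\sim R}|s_0(\tau)-s_1(\tau)|\le1 .
\]
Lemma~\ref{lem:complete} therefore gives a plan $\nu\ge v$. The function $2\Delta$ is a difference
of two plans, so $\nu\pm2\Delta$ satisfies the equations in \eqref{eq:plan}. It is nonnegative on
transcripts because $\nu\ge2|\Delta|$ there. The equations then make it nonnegative on all
histories.

There are at most $2^{m+1}$ histories. For each of them, $2^ms_b(h)$ is an integer that we count by
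trying all $\omega$. The other tables are obtained by sums, differences, absolute values, and
maxima.
\end{proof}

\begin{lemma}[Sharing]\label{lem:share}
Let $\sigma_0=\sigma+\Gamma$ and $\sigma_1=\sigma-\Gamma$ be plans. Sharing $b$ and playing
$\sigma_{b_i}$ independently in copy $i$ has the plan
$\sigma^{\otimes N}+(-1)^b\,\Gamma^{\otimes N}$.
\end{lemma}

\begin{proof}
The value of the plan at $(\tau_1,\dots,\tau_N)$ is
\[
   \E\prod_{i=1}^N\bigl(\sigma(\tau_i)+(-1)^{b_i}\Gamma(\tau_i)\bigr)
   =\sum_{U\subseteq[N]}\E\bigl[(-1)^{\sum_{i\in U}b_i}\bigr]
     \prod_{i\in U}\Gamma(\tau_i)\prod_{i\notin U}\sigma(\tau_i).
\]
Any proper subset of the shares is uniformly distributed. So the expectation on the right is $1$
for $U=\varnothing$, is $(-1)^b$ for $U=[N]$, and is $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hiding}]
\emph{Exactness.} By the two lemmas, steps 2 and 3 have the plans \eqref{eq:main} and
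\eqref{eq:corr}. Since $1-\alpha=2^N\alpha$, the plan of $\Commit(b)$ is
\[
   (1-\alpha)F_b+\alpha C_b=(1-\alpha)\,\mu^{\otimes N}+\alpha\,\nu^{\otimes N}=:M,
\]
which does not depend on $b$.

\emph{Cost.} Step 2 takes polynomial time and keeps a valid opening. Step 3 builds the tables of
Lemma~\ref{lem:anchors} and draws at most $mN$ answers from them, in time $2^{O(m)}$. For fixed
$d$ this gives $\E T^d\le\poly(m)+2^{-m^2}2^{O(m)}=\poly(m)$.

\emph{Explaining.} The numbers $M(\tau)$ and $w_b(\tau,\bot)=\alpha C_b(\tau)$ are computed from
the tables by the formulas above. The procedure outputs $\bot$ with probability
$w_b(\tau,\bot)/M(\tau)$. Every valid opening $o$ of $\tau$ to $b$ has the same weight
$w_b(\tau,o)=(1-\alpha)2^{-(N-1)}2^{-mN}$, and every other list has weight zero. So in the
remaining case we need a uniformly random valid opening.

Let $Z_i(b')$ count the ways to open $\tau_i,\dots,\tau_N$ to shares of parity $b'$. Then
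\[
   Z_{N+1}(b')=\one\{b'=0\},\qquad
   Z_i(b')=\sum_{b_i\in\{0,1\}}2^ms_{b_i}(\tau_i)\,Z_{i+1}(b'\oplus b_i).
\]
Start with $b'=b$. For $i=1,\dots,N$, draw $b_i$ in proportion to its term in this sum, draw
$\omega_i$ uniformly among the strings that open $\tau_i$ to $b_i$, and replace $b'$ by
$b'\oplus b_i$. The result is uniform, and the time is $2^{O(m)}$.

\emph{Binding.} Two lists of shares with different parities differ in some coordinate $i$.
\end{proof}

\section{Perfect zero knowledge}\label{sec:zk}

Fix $\Pi\in\SZK$. Let $S=S_x$ be the scheme of \ref{f:ov}. Let $S'$ be the scheme that \ref{f:ov}
and \ref{f:co} give for the complement of $\Pi$; it is binding on YES instances and hiding on NO
instances. Let $\varepsilon=\varepsilon(n)$ be a negligible bound on all four errors. The verifier
can decide finitely many short instances from a table, so we assume that $n$ is large, and in
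particular that $\varepsilon\le\frac12$.

We write $G=G_{x,r}$ for the graph of \ref{f:am} and $[q]$ for its vertex set. We choose a
polynomial $m=m(n)$ such that $S$ has size $m$, and such that $m\ge n$ and $m\ge q^2$ for every
$r$. As before, $N=m^2$. When $G$ is Hamiltonian, $H_0$ denotes its lexicographically first
Hamiltonian cycle, which can be found in time $2^{O(m)}$.

\subsection{The idea}

Theorem~\ref{thm:hiding} already gives $\SZK\subseteq\PZK$, by a protocol modeled on the one for
graph isomorphism \cite{GMW}. The prover runs $\Commit(0)$, producing a transcript $\tau$. The
verifier sends a random bit $c$. The prover answers $\Explain(\tau,c)$, and the verifier accepts
if this is a valid opening to $c$. On a NO instance it accepts with probability at most
$\frac12+N\varepsilon$. On a YES instance, for each fixed $c$, the transcript and the answer are
distributed as in $\Commit(c)$. So the verifier accepts with probability $1-\alpha$. The simulator
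guesses $c$ and runs $\Commit(c)$; by perfect hiding, its guess is right with probability exactly
$\frac12$. The full protocols add three things.

\paragraph{An efficient prover.} The prover above always runs the slow procedure $\Explain$. We
instead use $\Commit$ inside Blum's protocol, where a prover who knows a Hamiltonian cycle opens
only the values to which it committed.

\paragraph{An escape.} When a commitment that must be opened has $o=\bot$, the prover simply sends
$H_0$. This restores perfect completeness. It does not harm zero knowledge, because it happens
only on the reserve, where the simulator has time to find $H_0$ itself.

\paragraph{A committed challenge.} To obtain negligible soundness error in constantly many rounds,
the verifier first commits to a long challenge using $S'$. A dishonest verifier can occasionally
open this commitment in two ways, and an exact simulator cannot ignore that event. We make its
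probability at most $n2^{-N}$, and when it occurs the simulator finishes the transcript with
$\Explain$.

\subsection{The protocols}

We first set up $k$ parallel copies of Blum's protocol \cite{Blum}. Let $I=[k]\times[q]\times[q]$,
viewed as $k$ layers of $q\times q$ entries. A \emph{label} for a challenge $c\in\{0,1\}^k$ is a
tuple $y=(y_1,\dots,y_k)$. It specifies a set of entries $J(y)\subseteq I$ and values
$\beta_y\colon J(y)\to\{0,1\}$, as follows.
\begin{itemize}[leftmargin=1.6em]
\item If $c_i=0$, then $y_i$ is a permutation of $[q]$. All of layer $i$ lies in $J(y)$, and its
  values form the adjacency matrix of $y_i(G)$.
\item If $c_i=1$, then $y_i$ is a directed cycle through all of $[q]$. The entries of layer $i$ in
  $J(y)$ are the $q$ arcs of this cycle, and their values are $1$.
\end{itemize}
Suppose that $G$ is not Hamiltonian. Then every cycle through all of $[q]$ has an arc outside any
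given permuted copy of $G$. Hence any labels $y,y'$ for distinct challenges conflict:
\begin{equation}\label{eq:conflict}
   \beta_y(e)\ne\beta_{y'}(e)\quad\text{for some }e\in J(y)\cap J(y').
\end{equation}
In the following procedures, the honest prover holds a Hamiltonian cycle $H$ of $G$.

\begin{procedure}{$\Exch_k$}
\begin{itemize}[leftmargin=1.6em]
\item \emph{Commit step.} The prover draws independent uniform permutations $\pi_1,\dots,\pi_k$.
  It forms the table $B\in\{0,1\}^I$ whose layer $i$ is the adjacency matrix of $\pi_i(G)$. It runs
  $\Commit(B_e)$ for all $e\in I$, independently and in parallel, obtaining transcripts $\tau^e$ and
  values $o^e$.
\item \emph{Response to $c$.} Let $y_i=\pi_i$ if $c_i=0$, and $y_i=\pi_i(H)$ if $c_i=1$. If
  $o^e\ne\bot$ for all $e\in J(y)$, the prover sends $(y,(o^e)_{e\in J(y)})$. Otherwise it sends
  $H_0$.
\item \emph{Check.} A response is \emph{valid} if it is a Hamiltonian cycle of $G$, or if it is a
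  label $y$ for $c$ with a valid opening of $\tau^e$ to $\beta_y(e)$ for each $e\in J(y)$.
\end{itemize}
\end{procedure}

\begin{procedure}{$\Public_\lambda$}
\begin{enumerate}[leftmargin=2em]
\item The verifier sends a uniform $r$.
\item The parties run $\Exch_1$ sequentially $\lambda$ times. After each commit step the verifier
  sends a uniform bit as the challenge. It accepts if all responses are valid.
\end{enumerate}
\end{procedure}

\begin{procedure}{$\Short$}
\begin{enumerate}[leftmargin=2em]
\item The verifier sends a uniform $r$ and draws a uniform $c\in\{0,1\}^n$. It commits to each bit
  $c_i$ in $N$ independent copies of $S'$. All $nN$ copies run in parallel, with the prover as the
  receiver.
\item The parties run the commit step of $\Exch_n$.
\item The verifier reveals $c$ and opens all copies for each $c_i$ to that bit. If it fails to do
  so, the prover halts.
\item The prover responds to $c$. The verifier accepts if the response is valid.
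\end{enumerate}
\end{procedure}

\begin{theorem}[Perfect zero knowledge for $\SZK$]\label{thm:main}
Let $\Pi\in\SZK$ and $2\le\lambda\le n$. Then $\Public_\lambda$ and $\Short$ are black-box perfect
zero-knowledge proofs for $\Pi$ with perfect completeness.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item $\Public_\lambda$ is public-coin, has $O(\lambda)$ rounds, and has soundness error at most
  $2^{-\lambda}$ plus a negligible function. The running time of its simulator has polynomial
  moments.
\item $\Short$ has constantly many rounds and negligible soundness error. Its simulator runs in
  expected polynomial time.
\end{enumerate}
If $\Pi$ is also in $\NP$, then the running time of each prover, given a witness, has polynomial
moments.
\end{theorem}

\begin{corollary}\label{cor:class}
$\PZK=\HVPZK=\SZK$. In particular, $\PZK$ is closed under complement, and the problem
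\textnormal{\scshape Statistical Difference} is complete for it.
\end{corollary}

\begin{proof}
We have $\PZK\subseteq\HVPZK\subseteq\SZK$, the second inclusion by \cite{GSV,SV}, and
Theorem~\ref{thm:main} gives $\SZK\subseteq\PZK$. The other two statements hold for $\SZK$
\cite{Okamoto,SV}.
\end{proof}

\begin{theorem}[Arguments from one-way functions]\label{thm:arg}
If one-way functions exist, then every language in $\NP$ has a public-coin, black-box perfect
zero-knowledge argument with perfect completeness and negligible soundness error. The verifier
runs in strict polynomial time. The running times of the simulator and of the prover, given a
witness, have polynomial moments.
\end{theorem}

\subsection{One exchange}\label{sec:exchange}

In this subsection $S$ has hiding error at most $\frac12$, the graph $G$ is Hamiltonian, and
$k\le n$. For a transcript $\tau=(\tau^e)_{e\in I}$ of the commit step, put
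$M^I(\tau)=\prod_eM(\tau^e)$. The simulators use two procedures, neither of which is given $H$.
\begin{itemize}[leftmargin=1.6em]
\item $\Fake(c)$ draws a uniform label $y$ for $c$. It runs the commit step on the table that
  equals $\beta_y$ on $J(y)$ and $0$ elsewhere. It then prepares a response to $c$ from $y$ and
  $(o^e)_{e\in J(y)}$ by the prover's rule, including the escape to $H_0$.
\item $\Finish(\tau,c)$, for $M^I(\tau)>0$, draws a uniform label $y$ for $c$. It then draws
  $o^e$ from $\Explain(\tau^e,\beta_y(e))$, independently for $e\in J(y)$, and forms a response by
  the same rule. Let $K_c(\tau,z)$ be the probability that this response is $z$.
\end{itemize}

\begin{lemma}[One exchange]\label{lem:exchange}
Fix $\tau$, $c$, and $z$. Feed the receiver's messages in $\tau$, followed by $c$, either to the
honest prover or to $\Fake(c)$. In both cases, the probability of getting the answers in $\tau$
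and the response $z$ is
\begin{equation}\label{eq:exchange}
   M^I(\tau)\,K_c(\tau,z),
\end{equation}
read as $0$ when $M^I(\tau)=0$. In particular, the commit step has the plan $M^I$ for the honest
prover and for every $\Fake(c)$. The running times of $\Fake$ and of the prover, given $H$, have
polynomial moments, and $\Finish$ takes time $2^{O(m)}$.
\end{lemma}

\begin{proof}
Since $c$ is fixed, the table $B$ and the label $y$ are determined in both cases before the commit
step. In both cases $y$ is a uniform label for $c$, and $B$ agrees with $\beta_y$ on $J(y)$. Given
$(B,y)$, the runs of $\Commit$ are independent. So the probability of the answers in $\tau$
together with given values $(o^e)_{e\in J(y)}$ is
\[
   \prod_{e\in J(y)}w_{\beta_y(e)}(\tau^e,o^e)\prod_{e\notin J(y)}\sum_ow_{B_e}(\tau^e,o).
\]
By Theorem~\ref{thm:hiding}(a), this is zero if $M^I(\tau)=0$, and otherwise it equals
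\[
   M^I(\tau)\prod_{e\in J(y)}\frac{w_{\beta_y(e)}(\tau^e,o^e)}{M(\tau^e)} .
\]
This expression does not involve $B$. The last product is the probability that $\Finish$, having
drawn $y$, draws $(o^e)_{e\in J(y)}$. The response is the same function of $y$ and these values in
all three procedures, so averaging over $y$ gives \eqref{eq:exchange}.

We have $|I|\le m^2$. The prover and $\Fake$ perform an exhaustive search, for the anchors or for
$H_0$, only if some run of $\Commit$ enters the correction. This has probability at most
$m^22^{-m^2}$ and costs time $2^{O(m)}$, which gives polynomial moments. Finally, $\Finish$ makes
at most $m^2$ calls to $\Explain$ and at most one search for $H_0$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:arg}}

We need one more lemma, about the verifier's commitment in $\Short$. Call a transcript of step 1
\emph{bad} if, for some $i$, all $N$ copies for $c_i$ are ambiguous. If it is not bad, then at most
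one string $c$ can be opened in step 3.

\begin{lemma}[The committed challenge]\label{lem:challenge}
On a YES instance, step 1 of $\Short$ is bad with probability at most $n2^{-N}$, whatever the
verifier does. On a NO instance, whatever the prover does, the transcript of steps 1 and 2 given
any value of $c$ is within statistical distance $nN\varepsilon$ of the transcript given $c=0^n$.
\end{lemma}

\begin{proof}
For a transcript $\tau$ of $S'$, let $u(\tau)$ be $1$ if $\tau$ is ambiguous and $0$ otherwise.
For shorter histories let $u(h)=\E_\rho\max_au(h\rho a)$, with $\rho$ uniform. Then
$u(\varnothing)$ is the binding error of $S'$, which is at most $\frac12$ on a YES instance. Fix
$i$, and let $h_1,\dots,h_N$ be the current histories of the copies for $c_i$. In each round the
prover's messages in these copies are fresh, uniform, and independent. So $\prod_lu(h_l)$ is a
supermartingale, however the verifier answers. It starts at a value at most $2^{-N}$, and it ends
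at the indicator that all $N$ copies are ambiguous. A union bound over $i$ proves the first claim.

For the second claim, change the committed bits to $0$ one copy at a time. The prover and the rest
of the verifier together form a randomized receiver for the copy being changed. So each change
moves the distribution of the transcript by at most $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Completeness, rounds, and efficiency.} On a YES instance $G$ is Hamiltonian for every $r$.
The prover sends either valid openings or $H_0$, so the verifier always accepts. Both $S$ and $S'$
have constantly many rounds, which gives the round counts. In $\Public_\lambda$ every message of
the verifier is a uniform string. The verifier runs only base senders and receivers and checks
responses, so it takes strict polynomial time. If $\Pi\in\NP$, a witness gives $H$, and
Lemma~\ref{lem:exchange} bounds the prover's time.

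\emph{Soundness of $\Public_\lambda$.} Fix a NO instance and a deterministic prover. At a cost of
$2^{-n}$, we may fix an $r$ for which $G$ is not Hamiltonian. Let $E_i$ be the event that, after
the $i$-th commit step, the prover's responses to both challenges are valid. This event is
determined before the $i$-th challenge is drawn. When it does not occur, the prover passes that
exchange with probability at most $\frac12$. Hence
\[
   \Prb[\text{accept}]\le2^{-\lambda}+\Prb\Bigl[\bigcup_iE_i\Bigr].
\]
By \eqref{eq:conflict} and the last statement of Theorem~\ref{thm:hiding}, on $E_i$ the two
responses contain openings of some copy of $S$ to both bits. There are $\lambda q^2N$ copies in
all. Consider the cheating sender for $S$ that picks one copy at random, forwards its messages to
the honest receiver, emulates the rest of the protocol, and computes both responses in every
exchange. It opens its commitment to both bits with probability at least
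$\Prb[\bigcup_iE_i]/(\lambda q^2N)$. So $\Prb[\bigcup_iE_i]\le\lambda q^2N\varepsilon$.

\emph{Simulation of $\Public_\lambda$.} Fix a YES instance and a deterministic $V^*$. The
simulator obtains $r$ from $V^*$ and simulates the exchanges in order. Condition on the transcript
before some exchange. Let $Q(\tau)=M^I(\tau)\one\{\tau\sim V^*\}$, and let $c(\tau)$ be the
challenge that $V^*$ sends after $\tau$. By Lemma~\ref{lem:exchange}, the real exchange yields
$(\tau,z)$ with probability
\begin{equation}\label{eq:real}
   Q(\tau)\,K_{c(\tau)}(\tau,z).
\end{equation}

In one \emph{trial}, the simulator draws a uniform bit $g$ and runs $\Fake(g)$ against $V^*$. If
$c(\tau)=g$, it keeps $\tau$ and the response. Otherwise it rewinds $V^*$ and starts a new trial.
By Lemma~\ref{lem:exchange}, a trial keeps $(\tau,z)$ with exactly half the probability
\eqref{eq:real}. So each trial succeeds with probability $\frac12$, and the pair that is kept has
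the law \eqref{eq:real}. By induction over the exchanges, the whole transcript has the real
distribution.

Trial $j$ of an exchange is run with probability $2^{-(j-1)}$, and this is decided before its own
coins are drawn. For fixed $d$, the $d$-th moment of the time of one trial is at most $L^d$ for a
polynomial $L$. By Minkowski's inequality, the total time $T$ satisfies
\[
   (\E T^d)^{1/d}\le\lambda L\sum_{j\ge1}2^{-(j-1)/d}=\poly(n).
\]

\emph{Soundness of $\Short$.} Fix a NO instance and a prover. Except with probability
$2^{-n}+nq^2N\varepsilon$, the graph $G$ is not Hamiltonian and no copy of $S$ in step 2 is
ambiguous. In that case, by \eqref{eq:conflict}, at most one challenge has a valid response. Call
it $c^*$, and put $c^*=\bot$ if there is none or if we are in the exceptional case. Then $c^*$ is a
function of the transcript of steps 1 and 2. By Lemma~\ref{lem:challenge}, replacing that
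transcript by one independent of $c$ changes probabilities by at most $nN\varepsilon$. So
$\Prb[c=c^*]\le2^{-n}+nN\varepsilon$, and the soundness error is at most
$2^{1-n}+nN(q^2+1)\varepsilon$.

\emph{Simulation of $\Short$.} Fix a YES instance and a deterministic $V^*$. The simulator plays
step 1 as the honest prover, who only sends random strings there. Condition on the transcript of
step 1, and define $Q$ as above. Let $c(\tau)$ be the string that $V^*$ opens after $\tau$, or
$\bot$ if it fails to open. In the real interaction, a transcript $\tau$ with $c(\tau)=\bot$ has
probability $Q(\tau)$. A pair $(\tau,z)$ with $c(\tau)\ne\bot$ has probability \eqref{eq:real}.
The verifier's message in step 3 is determined by $\tau$, so it suffices to reproduce these
probabilities. The simulator proceeds as follows.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item Run $\Fake(0^n)$ against $V^*$, obtaining $\tau_0$. If $c(\tau_0)=\bot$, output $\tau_0$ and
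  stop. Otherwise set $g=c(\tau_0)$.
\item Repeatedly rewind $V^*$ to the end of step 1 and run $\Fake(g)$ with fresh coins, until a
  transcript $\tau$ with $c(\tau)\ne\bot$ appears.
\item If $c(\tau)=g$, output $\tau$ with the response prepared by $\Fake(g)$. Otherwise output
  $\tau$ with the response $\Finish(\tau,c(\tau))$.
\end{enumerate}

Every run of $\Fake$ produces a transcript with the law $Q$, whatever its argument. In particular,
each $\tau$ with $c(\tau)=\bot$ is output with probability $Q(\tau)$. Let $p$ be the probability
under $Q$ that $c(\tau)\ne\bot$. If $p=0$, nothing more is needed. Otherwise fix $g$ and a pair
$(\tau,z)$ with $c(\tau)\ne\bot$. A single iteration of (ii) leads to the output $(\tau,z)$ with
probability \eqref{eq:real}. This follows from Lemma~\ref{lem:exchange} if $c(\tau)=g$, and from
the definition of $K_{c(\tau)}$ if $c(\tau)\ne g$. So the loop outputs $(\tau,z)$ with probability
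$Q(\tau)K_{c(\tau)}(\tau,z)/p$ for every $g$. The loop is entered with probability $p$, and the
simulation is therefore exact.

The expected number of runs of $\Fake$ is $1$ if $p=0$, and $1+p\cdot\frac1p=2$ otherwise. Whether
a run takes place is decided before its coins are drawn, so their total expected time is
polynomial. The procedure $\Finish$ is called at most once, and only if $V^*$ has opened the same
transcript of step 1 to two different strings. That transcript must then be bad. By
Lemma~\ref{lem:challenge}, $\Finish$ adds at most $n2^{-m^2}2^{O(m)}=O(1)$ to the expected time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arg}]
Run $\Public_n$ with $r$ empty, and with the scheme of \ref{f:owf} at security parameter $n$ as
$S$. The arguments for completeness, efficiency, and simulation used only that $G$ is Hamiltonian
and that $S$ has hiding error at most $\frac12$, so they apply unchanged. In the soundness
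argument, the cheating sender has polynomial size whenever the prover does. Computational binding
then makes $\Prb[\bigcup_iE_i]$ negligible.
\end{proof}

\begin{remark}[Tails]\label{rem:tails}
Suppose that $\Pi$ has a proof with an exact simulator for the honest verifier whose running time
satisfies $\Prb[T>u\,L(n)]\le2^{-u^\gamma}$ for all integers $u\ge1$, where $L$ is a polynomial and
$\gamma>0$ is a constant. This includes strict polynomial-time simulators that may fail with
probability $\frac12$, since they can be repeated until they succeed. Truncating such a simulator
gives a strict polynomial-time sampler with error $2^{-\poly(n)}$, for any polynomial we choose.
Lemma~\ref{lem:pp} then gives $\Pi\in\PP$. So the polynomial moments in Theorem~\ref{thm:main}(a)
cannot be improved to such tails unless $\SZK\subseteq\PP$, and no relativizing proof can make
this improvement \cite{BCHTV}. The strict-time question remains open. By
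Corollary~\ref{cor:class}, it is now the same as asking whether the strict and the expected-time
definitions of perfect zero knowledge give the same class.
\end{remark}

\section*{AI Disclosure}

This paper, including its proofs, was written by an AI model. The proofs have not been formally
verified.

\appendix
\section{A self-contained containment in $\PP$}\label{app:pp}

The following lemma is the containment of Bouland et al.\ \cite{BCHTV}, in a form that tolerates a
very small error. We include a proof so that Remark~\ref{rem:tails} can be checked directly.

\begin{lemma}\label{lem:pp}
Let $\Pi$ have an interactive proof in which the verifier's coins and the transcript have total
length $\ell=\ell(n)$. Suppose that on YES instances a strict polynomial-time algorithm samples the
honest verifier's view to within statistical distance $\eta=2^{-3\ell-7}$. Then $\Pi\in\PP$. The
same holds relative to any oracle.
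\end{lemma}

\begin{proof}
\emph{The test.} Let $r\in\{0,1\}^\kappa$ denote the verifier's coins. Write $r\sim h$ if the
verifier with coins $r$ would send the messages $\rho_i$ in $h$. Let $f(r,h)$ be the probability
that the sampler outputs a pair $(r,\tau)$ such that $r\sim\tau$ and $\tau$ extends $h$. Let $A$ be
the sum of $f(r,\tau)$ over accepting pairs, and put
\[
   D=\sum_h\ \sum_{r,r'\sim h}\bigl(f(r,h)-f(r',h)\bigr)^2,\qquad \theta=2^{-2\ell-3}.
\]
After multiplication by a power of two, $A-D/\theta^2-\frac12$ is a difference of two
$\#\mathsf P$ functions. So its positivity can be decided in $\PP$. We show that it is positive on
YES instances and negative on NO instances.

\emph{YES instances.} For the real view, the analogue of $f(r,h)$ equals $2^{-\kappa}\sigma(h)$ for
every $r\sim h$, where $\sigma$ is the prover's plan. So each of the at most $2^{2\ell+1}$ terms of
$D$ is at most $4\eta^2$. This gives $D/\theta^2\le\frac1{32}$, while $A\ge\frac23-\eta$.

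\emph{NO instances.} If $D>\theta^2$, then $A-D/\theta^2<0$. Suppose instead that $D\le\theta^2$,
so that every difference in $D$ is at most $\theta$ in absolute value. Let
$g(h)=\min_{r\sim h}f(r,h)$, with $g(h)=0$ if there is no such $r$. Then
$g(\varnothing)\le2^{-\kappa}$. If some $r\sim h$ sends $\rho$ next, then
\[
   \sum_ag(h\rho a)\le\sum_af(r,h\rho a)=f(r,h)\le g(h)+\theta ,
\]
and otherwise the left side is zero. For a history $h$ of $j$ rounds, put
$v(h)=2^\kappa\max\{g(h)-j\theta,0\}$. This function satisfies the hypotheses of
Lemma~\ref{lem:complete}, so some prover has a plan $\nu\ge v$. If the proof has $t$ rounds, then
$f(r,\tau)\le2^{-\kappa}\nu(\tau)+(t+1)\theta$ whenever $r\sim\tau$. There are at most $2^\ell$
pairs $(r,\tau)$, and $t+1\le2^\ell$. Summing over accepting pairs and using soundness against
$\nu$ gives $A\le\frac13+2^{2\ell}\theta=\frac13+\frac18<\frac12$.
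\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AHrel} W.~Aiello and J.~H{\aa}stad. Relativized perfect zero knowledge is not BPP.
\emph{Information and Computation} 93, 1991.

\bibitem{AH} W.~Aiello and J.~H{\aa}stad. Statistical zero-knowledge languages can be recognized in
two rounds. \emph{J. Comput. Syst. Sci.} 42, 1991.

\bibitem{BMO} M.~Bellare, S.~Micali, and R.~Ostrovsky. Perfect zero-knowledge in constant rounds.
\emph{STOC}, 1990.

\bibitem{Blum} M.~Blum. How to prove a theorem so no one else can claim it. \emph{Proc. ICM}, 1986.

\bibitem{BCHTV} A.~Bouland, L.~Chen, D.~Holden, J.~Thaler, and P.~N. Vasudevan. On the power of
statistical zero knowledge. \emph{FOCS}, 2017. arXiv:1609.02888.

\bibitem{BCC} G.~Brassard, D.~Chaum, and C.~Cr\'epeau. Minimum disclosure proofs of knowledge.
\emph{J. Comput. Syst. Sci.} 37, 1988.

\bibitem{DKS} I.~Damg{\aa}rd, J.~Kilian, and L.~Salvail. On the (im)possibility of basing oblivious
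transfer and bit commitment on weakened security assumptions. \emph{EUROCRYPT}, 1999.

\bibitem{DLMST} F.~Dupuis, R.~Ligez, K.~Medhioub, L.~Salvail, and L.-C. Thibodeau. Post-quantum
perfect zero-knowledge arguments for NP from any one-way permutation. arXiv:2610.33185, 2026.

\bibitem{FGMSZ} M.~F\"urer, O.~Goldreich, Y.~Mansour, M.~Sipser, and S.~Zachos. On completeness and
soundness in interactive proof systems. \emph{Advances in Computing Research} 5, 1989.

\bibitem{GLMP} A.~G\"obel, J.~Liu, P.~Manurangsi, and M.~Pappik. Perfect sampling from rapid mixing.
arXiv preprint, 2024.

\bibitem{Goldreich} O.~Goldreich. \emph{Foundations of Cryptography: Basic Tools}. Cambridge
University Press, 2001.

\bibitem{GK} O.~Goldreich and A.~Kahan. How to construct constant-round zero-knowledge proof systems
for NP. \emph{J. Cryptology} 9, 1996.

\bibitem{GMW} O.~Goldreich, S.~Micali, and A.~Wigderson. Proofs that yield nothing but their validity
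or all languages in NP have zero-knowledge proof systems. \emph{J. ACM} 38, 1991.

\bibitem{GSV} O.~Goldreich, A.~Sahai, and S.~Vadhan. Honest-verifier statistical zero-knowledge equals
general statistical zero-knowledge. \emph{STOC}, 1998.

\bibitem{GMR} S.~Goldwasser, S.~Micali, and C.~Rackoff. The knowledge complexity of interactive proof
systems. \emph{SIAM J. Comput.} 18, 1989.

\bibitem{Gutoski} G.~Gutoski. On a measure of distance for quantum strategies. \emph{J. Math. Phys.}
53, 2012.

\bibitem{HNORV} I.~Haitner, M.-H. Nguyen, S.~J. Ong, O.~Reingold, and S.~Vadhan. Statistically hiding
commitments and statistical zero-knowledge arguments from any one-way function. \emph{SIAM J.
Comput.} 39(3):1153--1218, 2009.

\bibitem{IOS} T.~Itoh, Y.~Ohta, and H.~Shizuya. A language-dependent cryptographic primitive.
\emph{J. Cryptology} 10, 1997.

\bibitem{KMS} D.~Koller, N.~Megiddo, and B.~von Stengel. Fast algorithms for finding randomized
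strategies in game trees. \emph{STOC}, 1994.

\bibitem{LM} D.~Lanzenberger and U.~Maurer. Coupling of random systems. \emph{TCC}, 2020.

\bibitem{Malka} L.~Malka. How to achieve perfect simulation and a complete problem for
non-interactive perfect zero-knowledge. \emph{TCC}, 2008.

\bibitem{MalkaRounds} L.~Malka. Instance-dependent commitment schemes and the round complexity of
perfect zero-knowledge proofs. ECCC TR08-068, 2008.

\bibitem{NOVY} M.~Naor, R.~Ostrovsky, R.~Venkatesan, and M.~Yung. Perfect zero-knowledge arguments
for NP using any one-way permutation. \emph{J. Cryptology} 11:87--108, 1998.

\bibitem{Okamoto} T.~Okamoto. On relationships between statistical zero-knowledge proofs.
\emph{J. Comput. Syst. Sci.} 60, 2000.

\bibitem{OV} S.~J. Ong and S.~Vadhan. An equivalence between zero knowledge and commitments.
\emph{TCC}, LNCS 4948, pages 482--500, 2008.

\bibitem{PN} R.~Paes Leme and R.~Niazadeh. Combinatorial Bernoulli factories with polynomially many
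coins. arXiv:2611.17223, 2026.

\bibitem{SV} A.~Sahai and S.~Vadhan. A complete problem for statistical zero knowledge. \emph{J. ACM}
50, 2003.

\end{thebibliography}

\end{document}
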